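\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\M}{\widetilde{M}}
\newcommand{\X}{\widetilde{X}}
\newcommand{\V}{\widetilde{V}}
\newcommand{\J}{\widetilde{J}}
\newcommand{\Td}{\operatorname{Td}}
\newcommand{\CH}{\operatorname{CH}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\theoremstyle{remark}
\newtheorem*{rems}{Remarks}
\newtheorem*{nota}{Notation}

\begin{document}
\title[A converse to the blow-up formula]{A converse to the blow-up
formula\\ for Chern classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

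\begin{abstract}
The exact range of the blow-up formula for Chern classes under iteration
is determined. A closed symplectic, complex or projective manifold of real
dimension at least six can be blown up into every complex cobordism class
with the same Todd genus, and into no other. For a projective manifold $X$,
the classes of iterated blow-ups are characterised in the algebraic
cobordism of $X$ itself. This solves the Milnor--Hirzebruch problem on the
Chern numbers of connected projective manifolds, and the symplectic
geography problem, in all real dimensions at least six.
\end{abstract}

\maketitle

\section{Introduction}
Let $M$ be a closed symplectic or complex manifold of real dimension $2n$,
and let $\M$ be its blow-up along a submanifold $Z$. Geiges and
Pasquotto~\cite{GP} expressed the Chern classes of $\M$ in terms of those
of $M$, of $Z$ and of the normal bundle, extending the formula of Porteous
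and Lascu--Scott for algebraic varieties. Their formula has since been
carried over to almost complex manifolds~\cite{DuLi,Du} and to refined Chern
classes of complex manifolds~\cite{WYY}. On the algebraic side there are
versions for singular varieties~\cite{Al} and for weighted blow-ups of
stacks~\cite{MM,ACLP}.

All these results compute the effect of a given blow-up. For the geography
problem, to which the formula of~\cite{GP} was applied, one needs the
converse: which values can be attained by blowing up repeatedly? The
difficulty is that the centres have to be found inside the manifold, and
that their contributions can be added but not subtracted.

The geography problem goes back to Hirzebruch~\cite{Hirz}, who asked in 1958
which systems of Chern numbers belong to \emph{connected} projective
manifolds. This is known as the Milnor--Hirzebruch problem, and it is
described as largely open in~\cite{BK}. The almost complex analogue was
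solved by Geiges~\cite{Ge}. The symplectic analogue was solved in real
dimension $6$ by Halic~\cite{Ha}, see~\cite{TY} for arbitrary fundamental
groups, and in real dimension $8$ by Pasquotto~\cite{Pa}. In general
dimension, Johnston~\cite{Jo}, Wilfong~\cite{Wi} and
Solomadin--Ustinovskiy~\cite{SU} used blow-ups to control one Chern number,
the Milnor number $s_n$.

Here we turn the blow-up formula into a necessary and sufficient condition,
for all Chern numbers at once. For $n\geq 3$, a complex cobordism class
contains an iterated blow-up of $M$ if and only if it has the Todd genus of
$M$ (Theorem~\ref{thm:numbers}). Consequently, for $n\geq3$, every
cobordism class contains a connected projective manifold, and a connected
symplectic manifold with any given finitely presented fundamental group
(Corollary~\ref{cor:geography}). For projective manifolds we also prove the
converse at the level of Chern classes (Theorem~\ref{thm:classes}). There
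the conditions are an identity in $K$-theory and a single positivity
condition on $c_2$.

The idea of blowing up repeatedly inside exceptional divisors, and of
studying the semigroup of the resulting changes, comes from
\cite{Jo,Wi,SU}; compare~\cite{PS} for Hodge numbers modulo an integer. The
main new step is Proposition~\ref{prop:key}, which says that these changes
satisfy no linear inequality. Its proof creates a divisor $Z\times\PP^1$
with very negative normal bundle, and then blows up so many copies of $Z$
that the cost of creating the divisor becomes negligible.

\section{Iterated blow-ups}
\begin{nota}
From now on dimensions and ranks are complex, unless called real.
Varieties are defined over $\C$. We write $p\colon\PP(E)\to Z$ for the
bundle of lines in a vector bundle $E\to Z$, and $l$ for its tautological
line bundle. We put $\xi=-c_1(l)$. The trivial line bundle is denoted
by~$\C$.
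\end{nota}

An \emph{iterated blow-up} of a complex or symplectic manifold is the result
of finitely many blow-ups (possibly none), each along a closed complex or
symplectic submanifold of codimension at least $2$ in the preceding stage.
Symplectic blow-ups are those of McDuff~\cite{McD}, as described in
\cite[Section~2]{GP}. Their forms are defined up to deformation through
symplectic forms, and we allow such deformations between the steps. The
first lemma will let us do all constructions holomorphically.

\begin{lem}[Comparison]\label{lem:comparison}
Let $(M,\omega)$ be a closed symplectic manifold with a compatible almost
complex structure $J$ that is integrable near a compact complex submanifold
$Z$. Let $f\colon(\M,\J)\to(M,J)$ be the complex blow-up along $Z$. Then
$\M$ carries a $\J$-compatible symplectic form that is deformation
equivalent to the symplectic blow-up along~$Z$.
\end{lem}

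\begin{proof}
Identify the normal bundle $E$ with the symplectic orthogonal of $TZ$.
Suppose that a symplectic form $\omega'$ tames $J$, and that a closed
$2$-form $\theta$ on $\M$ tames $\J$ on the fibres of $p\colon\PP(E)\to Z$.
We have $f^*\omega'(v,\J v)\geq0$, with equality only if $v$ is zero or
tangent to such a fibre. By compactness, $f^*\omega'+\varepsilon\theta$
tames $\J$ for all small $\varepsilon>0$.

Take $\omega'=\omega$, and let $\theta$ be the Chern form of a metric on
$\OO(-\PP(E))$ that extends the natural metric of $l^*$ and is flat outside
a small neighbourhood of $\PP(E)$. This gives a $\J$-compatible symplectic
form. Since taming is a convex condition, it remains to realise McDuff's
form as a form taming~$\J$.

Choose a smooth retraction $\pi$ of a neighbourhood onto $Z$, with
$\ker d\pi=E$ along $Z$. Given local holomorphic equations
$w=(w_1,\dots,w_r)$ of $Z$, let $(e_j)$ be the frame of $E$ dual to $(dw_j)$,
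and consider $x\mapsto\sum w_j(x)e_j(\pi(x))$. A partition of unity on $Z$
patches these maps to a map $\Psi$ into $E$. Its differential along $Z$ is
the identity, so it defines a tubular neighbourhood. In a local frame,
$\Psi(x)=A(x)w(x)$ for a smooth complex matrix $A$ that is the identity on
$Z$. Hence $(x,\ell)\mapsto(\Psi(x),A(x)\ell)$, for lines $\ell\ni w(x)$,
identifies the complex blow-up diffeomorphically with the one defined by
$\Psi$. This identification is the identity on $\PP(E)$.

Let $\rho$ be the closed $2$-form on $E$ in McDuff's construction. Then
$\Psi^*\rho=\omega$ on $TM|_Z$, so $\Psi^*\rho-\omega=d\mu$ with $\mu$
vanishing to second order along $Z$. For a cut-off function $\lambda$ at a
small enough scale, $\omega'=\omega+d(\lambda\mu)$ is $C^0$-close to $\omega$
and equals $\Psi^*\rho$ near $Z$. It tames $J$, and by Moser's argument it is
isotopic to $\omega$ relative to $Z$. McDuff's form for $(\omega',\Psi)$ is
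$f^*\omega'+\varepsilon\theta'$, where $\theta'$ is closed and restricts to
the Fubini--Study form on the fibres of $p$. So it tames $\J$ for
small~$\varepsilon$.
\end{proof}

\section{The blow-up formula in cobordism}
Write $\LL=\bigoplus\LL_n$, with $\LL_n=\Omega^U_{2n}$, for the complex
cobordism ring. Let $I_n\subset\LL_n$ be the kernel of the Todd genus $\Td$,
so that $I=\bigoplus I_n$ is an ideal. For a partition $\lambda$, let
$s_\lambda$ be the monomial symmetric function of the Chern roots, and put
$s_j=s_{(j)}$. A \emph{Bott manifold} is a variety obtained from a point by
repeatedly passing to the projectivisation of a sum of line bundles.
Products of Bott manifolds are Bott manifolds.

We use the following facts. See~\cite{St} for the first two, and \cite{BR}
or \cite[Section~9.1]{BP} for the third.

\begin{itemize}
\item[(C1)] The group $\LL_n$ is free abelian of finite rank, and its
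elements are determined by their Chern numbers. Any classes $x_j\in\LL_j$,
$j\geq1$, with $s_j(x_j)\neq0$ are polynomial generators of $\LL\otimes\Q$.
\item[(C2)] The $\LL$-module $\Omega^U_*(BU(r))$ is generated by the
products $\PP^{a_1}\times\dots\times\PP^{a_r}$, each with the sum of its $r$
hyperplane bundles. Every homomorphism $\Omega^U_{2d}(BU(r))\to\R$ is a
linear combination of characteristic numbers.
\item[(C3)] Bott manifolds generate $\LL$ as a ring, and hence as a group.
\end{itemize}

Let $f\colon\M\to M$ be a symplectic or complex blow-up along $Z$, with
normal bundle $E$ of rank $r$ and exceptional divisor
$\widetilde{\imath}\colon\PP(E)\to\M$. The main theorem of~\cite{GP}, with
$p^*$ suppressed, is
\begin{equation}\label{eqn:GP}
c(\M)-f^*c(M)=-\widetilde{\imath}^{\,!}\Bigl[\frac{c(Z)}{\xi}
\Bigl((1-\xi)\sum_{i=0}^rc_i(E)(1+\xi)^{r-i}-c(E)\Bigr)\Bigr].
\end{equation}
For any bundle $E$ of rank $r$ over a closed stably complex manifold $Z$, put
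\[\beta(Z,E)=[\PP(l\oplus\C)]-[\PP(E\oplus\C)],\]
where the first term is a $\PP^1$-bundle over $\PP(E)$. This defines an
$\LL$-linear map $\Omega^U_*(BU(r))\to\LL$. Its image lies in $I$, since a
projective bundle has the Todd genus of its base. For complex manifolds, an
equivalent form of the next lemma is due to Hitchin~\cite[\S4.5]{Hit}.

\begin{lem}\label{lem:formula}
For closed $M$ we have $[\M]=[M]+\beta(Z,E)$.
\end{lem}

\begin{proof}
Multiply out a Chern number of $\M$ using~(\ref{eqn:GP}), the projection
formula, and the self-intersection formula
$\widetilde{\imath}^*\widetilde{\imath}^{\,!}(y)=-\xi y$. This shows that
each Chern number of $[\M]-[M]$ is a universal linear combination of the
characteristic numbers of $(Z,E)$. The same is true of $\beta(Z,E)$. The two
combinations agree if $Z$ is projective and $E$ is algebraic, because
$\PP(l\oplus\C)$ is then the blow-up of $\PP(E\oplus\C)$ along the zero
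section. By (C2) they always agree.
\end{proof}

Part (a) of the following lemma is a form of the known fact that $I$ is
generated by differences of birational varieties, cf.~\cite[Chapter~4]{LM}.

\begin{lem}[Generation]\label{lem:generation}
Let $n\geq2$.

{\rm(a)} The group $I_n$ is generated by the classes
$\beta(Z,L_1\oplus\dots\oplus L_r)$, where $r\geq2$ and the $L_i$ are line
bundles on a Bott manifold $Z$ of dimension $n-r$.

{\rm(b)} The space $I_n\otimes\Q$ is spanned by the classes
$\beta(Z,L\oplus\C)$, where $L$ is a line bundle and $\dim Z=n-2$.
\end{lem}

\begin{proof}
(a) Let $I'\subset I$ be the sum of the images of $\beta$ for all $r\geq2$.
This is an ideal, and by (C2) and (C3) it is additively generated by classes
of the stated kind. We claim that $[B]\equiv[\PP^1]^m$ modulo $I'$ for every
Bott manifold $B$ of dimension $m$. By (C3) and $\Td(\PP^1)=1$, this gives
$I'=I$.

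For $m\geq1$, write $B=\PP(E\oplus\C)$, where $E\neq0$ is a sum of line
bundles over a Bott manifold. Then $[B]\equiv[\PP(l\oplus\C)]$, with equality
if $E$ has rank one. The base $T=\PP(E)$ is a Bott manifold of dimension
$m-1$. If $L$ is a line bundle and $H$ a smooth divisor on $T$, then
$\PP(L\oplus\C)$ and $\PP(L(H)\oplus\C)$ differ by an elementary
transformation over $H$. They have a common blow-up, so they are congruent
by Lemma~\ref{lem:formula}. Writing $l=\OO(H_1-H_2)$ with smooth very ample
divisors $H_i$, we get $[B]\equiv[T][\PP^1]$. The claim follows by induction.

(b) For $j\geq2$ let $x_j=\beta(\PP^{j-2},E)$ with $E=\OO(1)\oplus\C$. We
compute $s_j(x_j)$. On each of the two projective bundles only the vertical
Chern roots contribute. Let $h$ be the hyperplane class of $\PP^{j-2}$, and
let $\zeta$ be the first Chern class of the dual tautological bundle in
question.

On $\PP(E\oplus\C)$ the stable vertical roots are $\zeta+h,\zeta,\zeta$, with
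product zero. The integral of $\zeta^ah^{j-a}$ is $(-1)^a$ for $a\geq2$ and
zero otherwise. Hence $s_j=j-1+2(-1)^j$. On $\PP(l\oplus\C)$ the roots are
$\zeta-\xi,\zeta$, again with product zero, so
\[s_j=(1+(-1)^{j-1})\int_{\PP(E)}\xi^{j-1}=(-1)^j-1.\]
Thus $s_j(x_j)=-j-(-1)^j\neq0$, and
$\LL\otimes\Q=\Q[\,[\PP^1],x_2,x_3,\dots]$. The monomials of degree $n$ other
than $[\PP^1]^n$ form a basis of $I_n\otimes\Q$. By $\LL$-linearity, each of
them has the required form.
\end{proof}

\section{Some geometric lemmas}
Fix $n\geq2$ and an origin $0\in\C^n\subset\PP^n$.

\begin{defn}
A \emph{tower} is an iterated blow-up $Y\to\PP^n$ all of whose centres lie
over the origin. Its \emph{weight} is $w(Y)=[Y]-[\PP^n]\in I_n$. The set of
all weights is denoted by~$S_n$.
\end{defn}

\begin{lem}[Transplanting]\label{lem:transplant}
Let $M$ be a closed symplectic, complex or projective manifold of dimension
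$n$, and let $a\in S_n$. Then $M$ has an iterated blow-up, in the same
category, of class $[M]+a$. Moreover, $S_n$ is closed under addition.
\end{lem}

\begin{proof}
In the complex case, identify a neighbourhood of a point of $M$ with a ball
about $0\in\C^n$, and perform there the blow-ups of a tower of weight $a$. By
Lemma~\ref{lem:formula} the class changes by $a$. If $M$ is projective, the
successive centres are algebraic by Chow's theorem, so all stages are
projective. In the symplectic case, choose a compatible almost complex
structure that is standard on a Darboux ball, and apply
Lemma~\ref{lem:comparison} at each step. For the last statement, let $M$ be a
tower and choose the point over the origin.
\end{proof}

We now look for centres in towers, with control over their normal bundles.

\begin{defn}
A \emph{corner} of codimension $r\geq1$ in a tower $Y$ is a non-empty
connected intersection $Z=D_1\cap\dots\cap D_r$ of smooth divisors that lie
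over the origin and have normal crossings. It is \emph{full} if every line
bundle on $Z$ extends to~$Y$.
\end{defn}

The normal bundle of such a corner is $\bigoplus\OO(D_i)|_Z$.

\begin{lem}[Twisting]\label{lem:twist}
Let $Z=D_1\cap\dots\cap D_r$ be a corner in $Y$. Let $L_1,\dots,L_r$ and $A$
be line bundles on $Y$, with $A$ ample. For every sufficiently large $t$
there are a tower $g\colon Y'\to Y$ and a corner
$Z'=D_1'\cap\dots\cap D_r'$ in $Y'$, mapped isomorphically onto $Z$ by $g$,
such that
\[\OO(D_i')|_{Z'}\cong g^*(L_i\otimes A^{-t})|_{Z'},\qquad i=1,\dots,r.\]
If $Z$ is full, so is $Z'$.
\end{lem}

\begin{proof}
For large $t$ the bundles $\OO(D_i)\otimes L_i^{-1}\otimes A^t$ are very
ample. By Bertini's theorem they have smooth divisors $H_i$ such that
$\sum D_i+\sum H_i$ has normal crossings. Blow up $D_1\cap H_1$, then the
preimage of $D_2\cap H_2$, and so on. Let $D_i'$ be the strict transform of
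$D_i$, and put $F_i=g^{-1}(D_i\cap H_i)$.

Near any point, the local equations $x_i$ of the $D_i$ and $y_i$ of the $H_i$
through that point are part of a coordinate system. There $g$ is the product
of the blow-ups of the origins of those $(x_i,y_i)$-planes for which both
coordinates occur, with the identity in the remaining coordinates. For such
an index, $D_i'$ is given by $x_i/y_i=0$. So the $D_i'$ have normal
crossings, their intersection $Z'$ maps isomorphically onto $Z$, and
$F_i|_{Z'}$ corresponds to $H_i|_Z$. The formula now follows from
$D_i'=g^*D_i-F_i$. Fullness is preserved because line bundles can be pulled
back from~$Y$.
\end{proof}

\begin{lem}[Projective bundles]\label{lem:bundles}
Let $Z$ be a corner of codimension $r$ in $Y$, and let $L_1,\dots,L_s$ be
line bundles on $Y$, where $2\leq s\leq r$. Then
$P=\PP((L_1\oplus\dots\oplus L_s)|_Z)$ is isomorphic to a corner of
codimension $r-s+1$ in some tower. This corner is full if $Z$ is.
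\end{lem}

\begin{proof}
Apply Lemma~\ref{lem:twist}, with $L_i$ trivial for $i>s$, and then blow up
$D_1'\cap\dots\cap D_s'$. The exceptional divisor $F$ and the preimages of
$D_{s+1}',\dots,D_r'$ have normal crossings. Their intersection is the
projectivisation of $\bigoplus_{i\leq s}(L_i\otimes A^{-t})|_Z$, which is
$P$. The Picard group of $P$ is generated by that of $Z$ and by $\OO(F)|_P$.
\end{proof}

\begin{lem}[Existence of corners]\label{lem:corners}
{\rm(a)} Every Bott manifold of dimension less than $n$ is isomorphic to a
full corner in some tower.

{\rm(b)} Let $Z$ be a connected smooth divisor in a Bott manifold of
dimension $n-1$. Then some tower contains, over the origin, a divisor
$D\cong Z\times\PP^1$ whose normal bundle has degree $-1$ on the lines
$\{z\}\times\PP^1$.
\end{lem}

\begin{proof}
(a) Blowing up the origin gives a corner of codimension $1$. If we blow up a
point of a corner $D_1\cap\dots\cap D_j$ with $j<n$, the strict transforms of
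the $D_i$ and the new exceptional divisor define a corner $\PP^{n-j-1}$. So
there is a corner that is a point, and it is full. Now apply
Lemma~\ref{lem:bundles} repeatedly. Its hypothesis $s\leq r$ says precisely
that $\dim P<n$.

(b) Realise the Bott manifold as a corner of codimension $1$, and blow up
$Z$. The strict transform of the Bott manifold meets the exceptional divisor
transversely in a copy of $Z$, which is thus a corner of codimension $2$.
Apply Lemma~\ref{lem:bundles} with $s=r=2$ and trivial $L_i$. Its proof
produces $Z\times\PP^1$ as the exceptional divisor of a blow-up along $Z$,
which gives the statement on the degree.
\end{proof}

\begin{lem}\label{lem:group}
The set $S_n$ generates the group $I_n$.
\end{lem}

\begin{proof}
Let $G$ be the subgroup generated by $S_n$, and take $Z,L_1,\dots,L_r$ as in
Lemma~\ref{lem:generation}(a). Realise $Z$ as a full corner in a tower $Y$,
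extend the $L_i$ to $Y$, and choose an ample bundle $A$ on $Y$. For
$t\in\Z$ put
\[b(t)=\beta\bigl(Z,\textstyle\bigoplus_i(L_i\otimes A^{-t})|_Z\bigr).\]
For large $t$, this is the change in weight caused by blowing up the corner
$Z'$ of Lemma~\ref{lem:twist}. Hence $b(t)\in G$ for large $t$. The Chern
numbers of $b(t)$ are polynomials in $t$ of degree at most $d=\dim Z$, so
\[\sum_{j=0}^{d+1}(-1)^j\binom{d+1}{j}b(t+j)=0.\]
Downward induction on $t$ gives $b(0)\in G$. By
Lemma~\ref{lem:generation}(a), $G=I_n$.
\end{proof}

\section{The absence of inequalities}
\begin{prop}\label{prop:key}
Let $n\geq3$. A homomorphism $\varphi\colon I_n\to\R$ that is non-negative on
$S_n$ is zero.
\end{prop}

Suppose that $\varphi\neq0$, and put $d=n-2\geq1$. Define a homomorphism
$\psi$ on $\Omega^U_{2d}(BU(1))$ by
\[\psi(Z,L)=\varphi(\beta(Z,L\oplus\C)).\]
By Lemma~\ref{lem:generation}(b), $\psi\neq0$. By (C2) there are an integer
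$0\leq k\leq d$ and characteristic classes $P_j\in H^{2j}(BU;\R)$ such that
\begin{equation}\label{eqn:psi}
\psi(Z,L)=\sum_{i=0}^k\int_Zc_1(L)^iP_{d-i}(TZ),\qquad P_{d-k}\neq0.
\end{equation}
We first show that the leading term has a sign, and then that this is
impossible.

\begin{lem}\label{lem:sign}
Let $Z$ be a connected smooth divisor in a Bott manifold of dimension $n-1$.
Let $H\subset Z$ be a smooth divisor, possibly empty, and put
$h=c_1(\OO(H))$. Then, with $h^0=1$,
\[(-1)^k\int_Zh^kP_{d-k}(TZ)\geq0.\]
\end{lem}

\begin{proof}
Take $D=Z\times\PP^1$ as in Lemma~\ref{lem:corners}(b), and let $L$ be the
restriction of its normal bundle to $Z\times\{\mathrm{pt}\}$. Blow up
$H\times\PP^1\subset D$. The strict transform of $D$ is isomorphic to $D$,
and its normal bundle is twisted by $\OO(-H\times\PP^1)$. Doing this $t$
times, we obtain a tower $Y_t$ with a copy of $D$ in which every slice
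$Z\times\{\mathrm{pt}\}$ has normal bundle in $Y_t$ topologically isomorphic
to $L(-tH)\oplus\C$.

These slices are disjoint. Blowing up $m$ of them gives another tower, so
\[\varphi(w(Y_t))+m\,\psi(Z,L(-tH))\geq0\qquad\text{for all }m\geq0.\]
Letting $m\to\infty$ with $t$ fixed, we find $\psi(Z,L(-tH))\geq0$ for every
integer $t\geq0$. By~(\ref{eqn:psi}) this is a polynomial in $t$ of degree at
most $k$. Its coefficient of $t^k$ is therefore non-negative, and this is the
expression in the lemma.
\end{proof}

The lemma applies in particular to every Bott manifold $Z$ of dimension $d$,
since $Z$ is a divisor in $Z\times\PP^1$.

\begin{proof}[Proof of Proposition~\ref{prop:key}]
We derive a contradiction in each of three cases.

\smallskip
(1) \emph{The case $k<d$.} Write $P_{d-k}=\sum a_\mu s_\mu$, summed over the
partitions of $d-k$. Among those with non-zero coefficient, choose
$\lambda=(\lambda_1,\dots,\lambda_q)$ with the largest number of parts. Let
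$V_e\subset\PP^{\lambda_1+1}$ be a smooth hypersurface of degree $e$, and put
\[W_e=V_e\times\PP^{\lambda_2}\times\dots\times\PP^{\lambda_q}.\]
By the product formula \cite[\S16]{MS}, $s_\mu[W_e]$ vanishes unless $\mu$
refines $\lambda$. A proper refinement has more than $q$ parts. So only
$\mu=\lambda$ contributes, and the same formula gives
\[P_{d-k}[W_e]=a_\lambda\,e(\lambda_1+2-e^{\lambda_1})
\prod_{j=2}^q(\lambda_j+1).\]
The values for $e=1$ and $e=4$ are non-zero and of opposite sign.

Now $Z=W_e\times\PP^k$ is a connected smooth divisor in a product of
projective spaces of dimension $n-1$. Apply Lemma~\ref{lem:sign} with
$H=W_e\times\PP^{k-1}$, which is empty if $k=0$. It gives
$(-1)^kP_{d-k}[W_e]\geq0$ for all $e$, a contradiction.

\smallskip
(2) \emph{The case $k=d\geq2$.} Here $P_0$ is a non-zero constant. Let
$L_\pm=\OO(\pm1,1,\dots,1)$ on $(\PP^1)^{d-1}$, let $Z=\PP(L_\pm\oplus\C)$,
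and let $H$ be the section with normal bundle $L_\pm$. Then
$\int_Zh^d=\pm(d-1)!$, and one of the two signs contradicts
Lemma~\ref{lem:sign}.

\smallskip
(3) \emph{The case $k=d=1$.} Here $\psi(Z,L)=a\deg L+b\chi(Z)$ with $a\neq0$,
where $\chi$ is the Euler number. Lemma~\ref{lem:sign}, for a point in
$\PP^1$, shows that $a<0$. Fix a tower $Y$ containing $D=Z\times\PP^1$ as in
Lemma~\ref{lem:corners}(b), with $Z=\PP^1$. Let $C_t\subset D$ be the graph
of a map $Z\to\PP^1$ of degree $t$. It is homologous to $C_0+tF$, where
$F=\{z\}\times\PP^1$. So its self-intersection in $D$ is $2t$, and
$D\cdot C_t=D\cdot C_0-t$. Its normal bundle $E$ in $Y$ therefore has degree
$t+D\cdot C_0$, and topologically $E\cong\det E\oplus\C$. Blowing up $C_t$
gives
\[\varphi(w(Y))+a(t+D\cdot C_0)+2b\geq0,\]
which is false for large $t$.
\end{proof}

\section{The converse for Chern numbers}
\begin{thm}[Converse of the blow-up formula]\label{thm:numbers}
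Let $M$ be a closed connected symplectic, complex or projective manifold of
real dimension $2n\geq6$. A class $\alpha\in\Omega^U_{2n}$ is represented by
an iterated blow-up of $M$, in the same category, if and only if
\[\Td(\alpha)=\Td(M).\]
More precisely, $S_n=I_n$, so all centres can be chosen over one given point
of $M$ (in the symplectic case, over one given Darboux ball).
\end{thm}

\begin{proof}
The condition is necessary by Lemma~\ref{lem:formula}. By
Lemma~\ref{lem:transplant} it remains to prove $S_n=I_n$.

A convex cone in $I_n\otimes\R$ other than the whole space lies in a closed
half-space through the origin. So by Proposition~\ref{prop:key} the convex
cone spanned by $S_n$ is the whole space. Let $a\in S_n$. By Carath\'eodory's
theorem, $-a$ is a non-negative combination of linearly independent elements
of $S_n$. All these vectors lie in the lattice $I_n$, so the coefficients are
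rational. Since $S_n$ contains $0$ and is closed under addition, we get
$-ma\in S_n$ for some integer $m\geq1$. Hence
\[-a=-ma+(m-1)a\in S_n.\]
Thus $S_n$ is a group, and it equals $I_n$ by Lemma~\ref{lem:group}.
\end{proof}

\begin{cor}[Geography]\label{cor:geography}
Let $n\geq3$. Every class in $\Omega^U_{2n}$ is represented by

{\rm(a)} a connected, simply connected smooth projective variety;

{\rm(b)} a closed connected symplectic manifold whose fundamental group is
any given finitely presented group.
\end{cor}

\begin{proof}
Blow-ups preserve connectedness and the fundamental group, so it suffices to
realise every integer as a Todd genus. Taking products with projective
spaces, we may do so in dimension at most $3$.

(a) For $a\geq1$ and $m\geq2$, a smooth hypersurface of bidegree $(a,m+1)$ in
$\PP^1\times\PP^m$ is connected and simply connected, by the Lefschetz
theorem. Its Todd genus is
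\[1-\chi(\PP^1\times\PP^m,\OO(-a,-m-1))=1+(-1)^m(a-1).\]
The cases $m=2$ and $m=3$ together give all integers.

(b) Torres and Yazinski \cite[Section~1]{TY} construct closed symplectic
manifolds of real dimension $6$ with any finitely presented fundamental group
and with $c_1c_2=24\Td$ equal to any multiple of~$24$.
\end{proof}

\begin{rems}
(1) By the Hattori--Stong theorem, cf.~\cite{St}, the corollary says that for
$n\geq3$ the Riemann--Roch congruences are the only restrictions on the Chern
numbers of connected projective or symplectic manifolds.

(2) Nothing is claimed about minimal varieties, nor about Hirzebruch's
question for surfaces.
\end{rems}

\section{The converse for Chern classes}
Let $X$ be a connected smooth projective variety of dimension $n\geq2$. To
compare the Chern classes of different iterated blow-ups of $X$, we push them
forward to $X$. This information is recorded by the algebraic cobordism group
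$\Omega_n(X)$ of Levine and Morel~\cite{LM}.

For a projective variety $W$, the group $\Omega_n(W)$ is generated by the
morphisms $f\colon Y\to W$ from smooth projective $n$-folds, and
$\Omega_*(\mathrm{pt})=\LL$. There is a homomorphism to the Grothendieck
group of coherent sheaves,
\[\tau\colon\Omega_n(W)\to G_0(W),\qquad\tau[f]=[Rf_*\OO_Y].\]
For each polynomial $P$ in the Chern classes there is a homomorphism
\[P\colon\Omega_n(W)\to\CH_*(W),\qquad P[f]=f_*P(TY).\]
These commute with push-forward. We write $1_X$ for the class of the identity
of~$X$.

\begin{thm}[Converse for Chern classes]\label{thm:classes}
An element $\alpha\in\Omega_n(X)$ is the class of an iterated blow-up
$\X\to X$ if and only if
\begin{itemize}
\item[(i)] $\tau(\alpha)=[\OO_X]$, and
\item[(ii)] $c_2(\alpha)-c_2(X)\in\CH^2(X)$ is the class of an effective
cycle, possibly zero.
\end{itemize}
\end{thm}

The plan is to apply Theorem~\ref{thm:numbers} transversally to subvarieties
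of $X$ of increasing codimension. For every irreducible subvariety $V$ choose
a resolution $\V\to V$. We need three known facts.

\begin{itemize}
\item[(A1)] The $\LL$-module $\Omega_*(W)$ is generated by the classes $[\V]$
with $V\subset W$. The map $\Omega_*(W)\to\CH_*(W)$, $[f]\mapsto f_*[Y]$, has
kernel $\LL_{>0}\cdot\Omega_*(W)$. For irreducible $W$, taking the class of
the general fibre defines an $\LL$-linear map $\deg\colon\Omega_*(W)\to\LL$.
See \cite[Sections 4.4 and~4.5]{LM}.
\item[(A2)] If $\dim W\leq n$, the kernel of $\tau$ is the degree $n$ part of
$I\cdot\Omega_*(W)$. Indeed, Dai and Levine~\cite{DL} identify the degree $n$
part of $\Omega_*(W)\otimes_\LL\LL/I$ with the image of the Grothendieck
group of sheaves of dimension at most $n$ in that of sheaves of dimension at
most $n+1$.
\item[(A3)] The blow-up of a smooth projective $n$-fold $X'$ along $C$, with
normal bundle $E$, has class in $\Omega_n(X')$ equal to $1_{X'}$ plus the
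push-forward of
\[\beta_C(E)=[\PP(l\oplus\C)\to C]-[\PP(E\oplus\C)\to C]\in\Omega_n(C).\]
This is the double point relation~\cite{LP} for the deformation to the normal
cone. Note that $\tau(\beta_C(E))=0$.
\end{itemize}

We have $I_0=I_1=0$. The group $I_2$ is generated by the weight
$\kappa\in S_2$ of a point blow-up, which has $(c_1^2,c_2)=(-1,1)$. Put
\[\FF^r=\sum_{s\geq r}I_s\cdot\Omega_{n-s}(X)\subset\Omega_n(X).\]
Then $\FF^{n+1}=0$, and $\FF^2=\ker\tau$ by (A2). By (A1), $\FF^r$ is
generated by the classes $a[\V]$, where $V\subset X$ has codimension
$s\geq r$ and $a\in I_s$.

\begin{lem}\label{lem:c2}
We have $c_2(\kappa[\V])=[V]$ for $V$ of codimension $2$, and the kernel of
$c_2\colon\FF^2\to\CH^2(X)$ is $\FF^3$.
\end{lem}

\begin{proof}
The generators of $\FF^3$ come from subvarieties of codimension at least $3$,
so $c_2$ vanishes on them. Modulo $\FF^3$, an element of $\FF^2$ has the form
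$\kappa z$ with $z\in\Omega_{n-2}(X)$. The Whitney formula and
$c_2(\kappa)=1$ show that $c_2(\kappa z)$ is the image of $z$ in $\CH^2(X)$.
If this vanishes, then $z\in\LL_{>0}\cdot\Omega_*(X)$ by (A1), and so
$\kappa z\in\FF^3$.
\end{proof}

\begin{lem}[Spreading out]\label{lem:spread}
Let $X'\to X$ be an iterated blow-up, $V\subset X$ an irreducible subvariety
of codimension $r\geq2$, and $a\in S_r$. There is an iterated blow-up
$X''\to X'$ with
\[[X''\to X]\equiv[X'\to X]+a[\V]\pmod{\FF^{r+1}}.\]
\end{lem}

\begin{proof}
There is a subvariety $V'\subset X'$ that maps birationally onto $V$. To find
it, take at each step the strict transform or, if the subvariety lies in the
centre, the closure of a rational section of the exceptional projective
bundle over it. Choose a Zariski open set $U\subset X'$ meeting $V'$, and a
smooth morphism $u\colon U\to\C^r$ with $u^{-1}(0)=V'\cap U$.

Take an $r$-dimensional tower of weight $a$, with centres $Z_j$ and normal
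bundles $E_j$. Its pull-back under $u$ is a sequence of blow-ups of $U$ with
centres $(V'\cap U)\times Z_j$, whose normal bundles are pulled back from the
$E_j$. We extend this sequence over $X'$ one step at a time. The closure of
the next centre lies over $V'$ and is smooth over $U$. By embedded
resolution~\cite{Hiro}, its strict transform becomes smooth after some
auxiliary blow-ups with smooth centres over $V'\setminus U$. We then blow up
this strict transform. Let $X''$ be the final stage.

All centres lie over $V$. By (A3), the difference $[X''\to X]-[X'\to X]$ is
the image of a class $\delta\in\Omega_n(V)$, namely the sum of the
push-forwards of the $\beta_C(E)$ over all centres $C$. Since
$\tau(\delta)=0$, (A1) and (A2) give
\[\delta=a'[\V]+\sum_ia_i[\V_i]\]
with $a',a_i\in I$ and $V_i\subsetneq V$. Here $a'=\deg\delta$. The auxiliary
centres do not dominate $V$, and the others have general fibres $Z_j$. So
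$a'=\sum_j\beta(Z_j,E_j)=a$. The remaining terms map into $\FF^{r+1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:classes}]
By (A3), each blow-up adds to the class over $X$ the push-forward of some
$\beta_C(E)$, where we may take $C$ connected. This leaves $\tau$ unchanged.
The class $c_2(\beta_C(E))\in\CH_{n-2}(C)$ is zero if $C$ has codimension
greater than $2$. In codimension $2$ it equals $[C]$, since the fibres of the
two bundles over $C$ have Euler numbers $4$ and $3$. As effective cycles push
forward to effective cycles, (i) and (ii) are necessary.

Conversely, assume (i) and (ii), and write $c_2(\alpha)-c_2(X)=\sum[V_j]$,
with repetitions allowed. Apply Lemma~\ref{lem:spread} with $a=\kappa$ to
each $V_j$ in turn. By Lemma~\ref{lem:c2}, the resulting iterated blow-up
satisfies $\alpha-[X'\to X]\in\FF^3$.

Now suppose that $\alpha-[X'\to X]\in\FF^r$ for some $r\geq3$. Modulo
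$\FF^{r+1}$, this difference is a finite sum of terms $a[\V]$ with $V$ of
codimension $r$ and $a\in I_r$. By Theorem~\ref{thm:numbers} we have
$I_r=S_r$, so Lemma~\ref{lem:spread} applies to each term in turn. It
produces an iterated blow-up $X''$ of $X'$ with
$\alpha-[X''\to X]\in\FF^{r+1}$. Since $\FF^{n+1}=0$, we reach $\alpha$ after
finitely many steps.
\end{proof}

\section{Special cases}
(1) \emph{Surfaces:} For $n=2$ every blow-up increases $c_2$, and $S_2$
consists of the non-negative multiples of $\kappa$. So the dimension bound in
Theorem~\ref{thm:numbers} is sharp. This is also the origin of condition (ii)
in Theorem~\ref{thm:classes}.

\smallskip
(2) \emph{Threefolds:} Blowing up a point changes $(c_1^3,c_3)$ by $(-8,2)$.
Blowing up a curve with Euler number $\chi$ and normal bundle $E$ changes it
by $(-2\deg E-3\chi,\chi)$. The number $c_1c_2$ stays fixed.

Here is an explicit inverse to the point blow-up. In the exceptional plane
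and its successive strict transforms, blow up a smooth quartic, a smooth
cubic and a line. At these three moments the plane has normal bundle
$\OO(-1)$, $\OO(-5)$ and $\OO(-8)$. So $(\deg E,\chi)$ takes the values
$(12,-4)$, $(-6,0)$ and $(-7,2)$, and the total change is
\[(-8,2)+(-12,-4)+(12,0)+(8,2)=(0,0).\]

\smallskip
(3) \emph{Rational varieties:} Taking $M=\PP^n$ with $n\geq3$, we see that a
cobordism class contains a smooth projective rational variety if and only if
its Todd genus is~$1$.

\smallskip
(4) \emph{Restoring the Chern classes:} Let $X'\to X$ be an iterated blow-up
of a projective manifold whose centres lie over a closed subset of
codimension at least $3$. Then $1_X-[X'\to X]\in\FF^3$ by
Lemma~\ref{lem:c2}. The last paragraph of the proof of
Theorem~\ref{thm:classes} continues $X'$ to an iterated blow-up
$f\colon\X\to X$ of class $1_X$. For every polynomial $P$ in the Chern
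classes we then have
\[f_*P(T\X)=P(TX)\quad\text{in }\CH^*(X).\]

\end{document}
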